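# The $\mathfrak M_H(G)$-conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $\mathrm{GL}_2$ main conjecture of Coates, Fukaya, Kato, Sujatha and Venjakob rests on their conjecture that the dual Selmer group of an ordinary elliptic curve lies in the category $\mathfrak M_H(G)$. We disprove this conjecture in its original form, with an explicit curve over $\mathbb Q$ and $p=5$. The general conjecture also fails for a false Tate curve extension at every odd $p$, and for a $\mathbb Z_3^2$-extension. More generally, a curve satisfies the conjecture over all finite extensions of its base field only in the case already known, where an isogenous curve always has $\mu=0$.

## 1. Introduction

Let $p$ be an odd prime and $E$ an elliptic curve over a number field $F$, with good ordinary reduction at all primes above $p$. A $p$-adic Lie extension $F_\infty/F$ is *admissible* if it contains the cyclotomic $\mathbb Z_p$-extension $F^{\rm cyc}$ and only finitely many primes ramify in it. Put
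$$G=\mathrm{Gal}(F_\infty/F),\quad H=\mathrm{Gal}(F_\infty/F^{\rm cyc}),\quad \Lambda(G)=\mathbb Z_p[[G]],\quad \Omega(G)=\mathbb F_p[[G]].$$
Let $X(E/F_\infty)$ be the Pontryagin dual of the $p^\infty$-Selmer group. The category $\mathfrak M_H(G)$ consists of the finitely generated $\Lambda(G)$-modules $X$ such that $X/X[p^\infty]$ is finitely generated over $\Lambda(H)$.

**The $\mathfrak M_H(G)$-conjecture.** *$X(E/F_\infty)$ lies in $\mathfrak M_H(G)$.*

The original statement [CFKSV, Conjecture 5.1] is the case $F=\mathbb Q$, $p\ge5$, $F_\infty=\mathbb Q(E[p^\infty])$. For the general statement see [CS] and [Li, §3]. The characteristic elements of [CFKSV] are defined only for modules in $\mathfrak M_H(G)$, so their main conjecture presupposes this one.

**Previous results.** The conjecture holds if $G$ is pro-$p$ and $X(E'/F^{\rm cyc})$ is finitely generated over $\mathbb Z_p$ for a curve $E'$ isogenous to $E$ ([CFKSV, Proposition 5.6], [CS, Theorem 2.1]). Lim and Qin [LQ] develop characteristic elements modulo $p$ in this "$\mu=0$" setting. Beyond it, there are criteria comparing the $\mu$-invariant $\mu_G$ over $F_\infty$ with the cyclotomic one [CSS, CS, Li]. The conjecture is still stated as open in [KMS], where an analogue for non-cyclotomic $\mathbb Z_p$-extensions at supersingular primes is shown to fail.

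**Theorem A.** *Let $E/\mathbb Q$ be the curve*
$$y^2=x^3+x^2-1187202\,x-570445272,$$
*or any quadratic twist of it with good reduction at $5$. It has no complex multiplication and is ordinary at $5$. Let $F_\infty=\mathbb Q(E[5^\infty])$ and $G=\mathrm{Gal}(F_\infty/\mathbb Q)\subset\mathrm{GL}_2(\mathbb Z_5)$. Then $-1\in G$. The summand $X^-$ of $X(E/F_\infty)$ on which $-1$ acts as $-1$ is $\Lambda(G)$-torsion, has no nonzero $5$-torsion, and is not finitely generated over $\Lambda(H)$. In particular*
$$X(E/F_\infty)\notin\mathfrak M_H(G).$$

The cause is not a failure of Mazur's conjecture: the corresponding cyclotomic module is torsion (Proposition 4.4).

Suppose now that $E[p]\subset E(F)$. For $v\mid p$ let $W_v\subset E[p]$ be the kernel of reduction. Call $E$ *balanced* if every line $W'\subset E[p]$ satisfies
$$\sum_{v\,:\,W_v=W'}[F_v:\mathbb Q_p]\le\tfrac12[F:\mathbb Q].$$
This condition is unchanged by enlarging $F$, so it makes sense for every $E$ with good ordinary reduction above $p$. Every isogeny class contains a balanced curve (Lemma 5.2).

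**Theorem B.** *Let $E/F$ be balanced, with $E[p]\subset E(F)$.*

1. *There is an admissible $F_\infty/F$ with $G\cong\mathbb Z_p^d\rtimes\mathbb Z_p$ such that $X(E/F_\infty)$ is torsion with $\mu_G=0$. The same conclusion holds for a false Tate curve extension $K(\mu_{p^\infty},m^{1/p^\infty})/K$, for some finite layer $K$ of $F^{\rm cyc}/F$ and some $m\in K^\times$.*
2. *For each of these two extensions, the $\mathfrak M_H(G)$-conjecture holds if and only if $X(E/F^{\rm cyc})$ is finitely generated over $\mathbb Z_p$.*

Part 1 is unconditional over every number field. By contrast, the torsion theorem [HV, Theorem 2.8] assumes that the cyclotomic module is torsion.

**Corollary.** *Let $E/F$ have good ordinary reduction above $p$. The following are equivalent.*

- *The $\mathfrak M_H(G)$-conjecture holds for $E$ and all admissible extensions of all finite extensions of $F$.*
- *There is a curve $E'$, isogenous to $E$ over $F$, such that $X(E'/K^{\rm cyc})$ is finitely generated over $\mathbb Z_p$ for every finite $K/F$.*

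**Theorem C.** *There are counterexamples with $X(E/F_\infty)$ torsion and $\mu_G=0$ in both of the following settings.*

1. *For every odd $p$, with $F_\infty/F$ a false Tate curve extension of a suitable number field.*
2. *For $p=3$ and $G\cong\mathbb Z_3^2$, with infinitely many $j$-invariants over $F=\mathbb Q(\sqrt{-2},\sqrt{-3},\sqrt{-11})$.*

**The mechanism.** Like [GV] and [LQ], we work modulo $p$. If the lines $W_v$ are governed by a real quadratic field, real units make the mod $p$ Selmer group over $F^{\rm cyc}$ infinite (§3). Tame ramification in $F_\infty/F^{\rm cyc}$ can obstruct the first-order deformation of these classes, and then $X/pX$ is $\Omega(G)$-torsion. These two facts together contradict the conjecture (§2).

We do not decide the original conjecture for curves with surjective mod $p$ representation. Our results contradict neither Greenberg's $\mu=0$ conjecture over $\mathbb Q$ nor the formulation of the main conjecture by Selmer complexes in [FK].

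**Notation.** We write $F_n$ for the layer of degree $p^n$ in $F^{\rm cyc}/F$, $B^\vee$ for a Pontryagin dual, and $B/p$ for $B\otimes\mathbb F_p$. The Galois group of the maximal extension of $K$ unramified outside $S$ is $G_S(K)$.

## 2. A criterion and a rank bound

In this section $W=E[p]\subset E(F)$, the lines $W_v$ are not all equal, and $F_\infty/F$ is admissible with $G$ pro-$p$. Write $\Lambda=\Lambda(G)$ and $\Omega=\Omega(G)$. Call a finitely generated $\Lambda$-module *small* if it is finitely generated over $\Lambda(H)$. Both the small modules and $\mathfrak M_H(G)$ are closed under subquotients and extensions [CFKSV, §§2–3].

Let $T$ be the Tate module of $E$, and $T_v$ that of its reduction at $v\mid p$. Let $S$ be a finite set of places containing those above $p\infty$ and those ramified in $F_\infty$. Let $M$ be a discrete $p$-primary $G$-module. If $pM\ne0$, we also require $S$ to contain the bad primes of $E$.

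As in [Ne], let $\mathcal H^i(M)$ be the cohomology of
$$\mathrm{Cone}\Big(C^\bullet(G_S(F),T\otimes M)\to\bigoplus_{v\mid p}C^\bullet(F_v,T_v\otimes M)\Big)[-1].$$
This complex is exact in $M$. Put
$$R(F,M)=\ker\Big(H^1(G_S(F),T\otimes M)\to\bigoplus_{v\mid p}H^1(F_v,T_v\otimes M)\Big),$$
and use the same notation over extensions of $F$. There is an exact sequence
$$\bigoplus_{v\mid p}H^0(F_v,T_v\otimes M)\to\mathcal H^1(M)\to R(F,M)\to0.\tag{1}$$
Set $\mathcal X=\mathcal H^1(\Lambda^\vee)^\vee$ and $\mathcal Y_S=\mathcal H^1(\Omega^\vee)^\vee$. These are right modules, which we identify with left modules through $g\mapsto g^{-1}$.

**Lemma 2.1.**

(a) *For every finitely generated $\Lambda$-module $P$ we have $\mathcal X\otimes_\Lambda P=\mathcal H^1(P^\vee)^\vee$. The same holds for $\mathcal Y_S$ and $\Omega$-modules. In particular $\mathcal X/p=\mathcal Y_S$ when $S$ contains the bad primes.*

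(b) *There is a presentation $\Lambda^h\to\Lambda^h\to\mathcal X\to0$.*

(c) *There are maps $X(E/F_\infty)\twoheadleftarrow R(F,\Lambda^\vee)^\vee\hookrightarrow\mathcal X$ with small kernel and cokernel. Up to small modules, $\mathcal Y_S$ is independent of $S$.*

*Proof.* (a) We have $\mathcal H^0(\mathbb F_p)=\bigcap W_v=0$. Since $G$ is pro-$p$, dévissage gives $\mathcal H^0(M)=0$ for all $M$. The functor $P\mapsto\mathcal H^1(P^\vee)^\vee$ is therefore right exact, and (a) follows from a free presentation of $P$.

(b) The image of $H^2(G_S(F),W)$ in $\bigoplus_{v\mid p}H^2(F_v,W)\cong\bigoplus_{v\mid p}W$ contains all vectors with sum zero. Since $\sum W_v=W$, this image surjects onto $\bigoplus W/W_v$. Hence $\mathcal H^3(\mathbb F_p)=0$.

The global complex and the sum of the local complexes both have Euler characteristic $-[F:\mathbb Q]$. So $\mathcal H^1(\mathbb F_p)$ and $\mathcal H^2(\mathbb F_p)$ have the same dimension $h$. By (a) and Nakayama's lemma, $\mathcal X$ is minimally generated by $h$ elements.

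Let $\mathfrak m$ be the maximal ideal of $\Lambda$. The sequence $0\to\mathbb F_p\to\Lambda^\vee\to\mathfrak m^\vee\to0$ gives an exact sequence
$$\mathcal H^2(\mathbb F_p)^\vee\to\mathcal X\otimes_\Lambda\mathfrak m\to\mathcal X.$$
Thus $\dim\mathrm{Tor}_1^\Lambda(\mathcal X,\mathbb F_p)\le h$, and $h$ relations suffice.

(c) By [CG, Theorem 2.13 and Proposition 4.3], the Selmer condition over $F_\infty$ above $v\mid p$ is that a class vanish in the local cohomology of $T_v\otimes\mathbb Q_p/\mathbb Z_p$. By Shapiro's lemma, the Selmer group is therefore the kernel of
$$R(F,\Lambda^\vee)\to\bigoplus_{v\in S,\ v\nmid p\infty}H^1(F_v,T\otimes\Lambda^\vee).\tag{2}$$
Each local term in (1) and (2) is coinduced from a module over a decomposition group, and that module is cofinitely generated over $\mathbb Z_p$. The decomposition groups have open image in $G/H$, so the duals of these terms are small. The same argument applies to $\Omega^\vee$, where enlarging $S$ changes $R(F,\Omega^\vee)$ by a subquotient of the new local terms. ∎

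If $G$ is torsion-free, $\Omega$ is a Noetherian domain [AB]. We then define the integer
$$r(F_\infty/F)=\mathrm{rank}_\Omega\,X(E/F_\infty)/p.$$
Small modules have rank zero, so $r(F_\infty/F)=\mathrm{rank}_\Omega\,\mathcal Y_S$ for every permitted $S$. For a finite subextension $K/F$,
$$r(F_\infty/K)=[K:F]\,r(F_\infty/F).\tag{3}$$

**Proposition 2.2.**

(a) *The following are equivalent: $X(E/F_\infty)$ is small; $R(F^{\rm cyc},\mathbb F_p)$ is finite; $X(E/F^{\rm cyc})$ is finitely generated over $\mathbb Z_p$.*

(b) *Suppose $G$ is torsion-free and $r(F_\infty/F)=0$. Then $\mathcal X[p]=0$, and $X(E/F_\infty)$ is torsion with $\mu_G=0$. Moreover $X(E/F_\infty)\in\mathfrak M_H(G)$ if and only if the conditions in (a) hold.*

*Proof.* (a) By Lemma 2.1(a) and (1), $(\mathcal X/p)_H$ is finite exactly when $R(F^{\rm cyc},\mathbb F_p)$ is. Nakayama's lemma and Lemma 2.1(c) give the first equivalence. The second is the special case $F_\infty=F^{\rm cyc}$.

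(b) Let $\Theta$ be a square presentation matrix for $\mathcal X$. Its reduction modulo $p$ has torsion cokernel, so it is injective. Hence $\Theta$ is injective and $\mathcal X$ is torsion. If $px=\Theta y$, then $y=py'$ and $x=\Theta y'$, so $\mathcal X[p]=0$. Thus $\mathcal X$ lies in $\mathfrak M_H(G)$ exactly when it is small. Now apply Lemma 2.1(c). ∎

For a nonzero homomorphism $\xi:G\to\mathbb F_p$, let $M_\xi$ be $\mathbb F_p[\epsilon]/(\epsilon^2)$ with $g$ acting as $1+\xi(g)\epsilon$. It is a self-dual extension of $\mathbb F_p$ by $\mathbb F_p$.

**Proposition 2.3.** *If $G$ is uniform, then*
$$\begin{aligned}r(F_\infty/F)&\le\dim\mathrm{im}\big(\mathcal H^1(M_\xi)\to\mathcal H^1(\mathbb F_p)\big)\\&\le\#\{v\mid p\}+\dim\mathrm{im}\big(R(F,M_\xi)\to R(F,\mathbb F_p)\big).\end{aligned}$$

*Proof.* Present $\mathcal Y_S$ on $h=\dim\mathcal H^1(\mathbb F_p)$ generators by a matrix $\Theta$ with entries in the maximal ideal of $\Omega$. Under $\Omega\to\mathbb F_p[\epsilon]/(\epsilon^2)$ this matrix becomes $\epsilon\Theta_\xi$. Let $\rho$ be the rank of $\Theta_\xi$.

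By Lemma 2.1(a), $\dim\mathcal H^1(M_\xi)=2h-\rho$. The sequence
$$0\to\mathcal H^1(\mathbb F_p)\to\mathcal H^1(M_\xi)\to\mathcal H^1(\mathbb F_p)$$
is exact, so the first image in the statement has dimension $h-\rho$.

The graded ring of $\Omega$ for its maximal ideal is a commutative polynomial ring [DDMS, Theorem 7.24]. The linear part of $\Theta$ specializes to $\Theta_\xi$, so some $\rho$ of its columns are independent over this ring. Taking leading terms in a relation shows that the same columns of $\Theta$ are independent over $\Omega$. Hence $\mathrm{rank}\,\mathcal Y_S\le h-\rho$. The second inequality follows from (1). ∎

## 3. Real quadratic fields force large cyclotomic Selmer groups

Let $E[p]\subset E(F)$. Say that $E/F$ has *real quadratic type* if there are

- a real quadratic field $k\subset F$ in which $p$ splits as $v_1v_2$, and
- distinct lines $W_1,W_2\subset E[p]$ with $W_v=W_i$ for all $v\mid v_i$.

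Such a curve is balanced. The next lemma is in the spirit of the positive $\mu$-invariants found by Greenberg [Gr, §5] and Drinen [Dr].

**Lemma 3.1.** *If $E/F$ has real quadratic type, then $X(E/F^{\rm cyc})$ is not finitely generated over $\mathbb Z_p$.*

*Proof.* The group $\mathcal O_{k_n}^\times/p$ has dimension $2p^n-1$. The field $k_n$ has one prime above $v_2$. The completion there has degree $p^n$ and does not contain $\mu_p$, so its units modulo $p$-th powers have dimension $p^n$. The global units that are $p$-th powers at this prime therefore span a space of dimension at least $p^n-1$.

The map $k_n^\times/p\to k(\mu_{p^\infty})^\times/p$ is injective, because $\mu_p\not\subset k_n$. By Kummer theory, the further map to $(F^{\rm cyc})^\times/p$ has finite kernel. We obtain infinitely many classes in
$$H^1(G_S(F^{\rm cyc}),\mu_p)\cong H^1(G_S(F^{\rm cyc}),W_1)$$
that vanish above $v_2$. They also satisfy the local conditions above $v_1$, where $W_v=W_1$. So $R(F^{\rm cyc},\mathbb F_p)$ is infinite, and Proposition 2.2(a) applies. ∎

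## 4. Proof of Theorem A

In this section $p=5$.

### 4.1. A totally real octic field

Put $\phi=(1+\sqrt5)/2$ and define positive numbers $\beta,\beta'$ by
$$\beta^2=\frac{9+\sqrt5}{2}=4+\phi,\qquad\beta'^2=\frac{9-\sqrt5}{2}.$$
Then $\beta\beta'=\sqrt{19}$. The field $N=\mathbb Q(\beta,\beta')$ is the splitting field of $x^4-9x^2+19$. It is totally real, with dihedral Galois group of order $8$.

Let $k=\mathbb Q(\sqrt{19})$. The group $\Delta=\mathrm{Gal}(N/k)\cong(\mathbb Z/2)^2$ is generated by $z:(\beta,\beta')\mapsto(-\beta,-\beta')$ and $\tau:\beta\leftrightarrow\beta'$. We use the elements
$$\pi=(\beta+\beta')^2=9+2\sqrt{19},\qquad\varepsilon=170+39\sqrt{19},\qquad\varepsilon'=39+4\sqrt{95},$$
$$\eta=(2+\beta)(\sqrt5-\beta)=\frac{3\sqrt5-9}{2}+(\sqrt5-2)\beta.$$
In their quadratic fields, $\pi$ has norm $5$, while $\varepsilon$ and $\varepsilon'$ have norm $1$. The elements $2+\beta$ and $\eta$ are units, since $(2+\beta)(2-\beta)=-\phi$ and $\eta\cdot z\eta=1$.

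*The primes above $5$.* The completions of $N$ above $5$ are $\mathbb Q_5(\sqrt5,b)$, where $b^2=9/2$ is a nonsquare modulo $5$. So there are two such primes, each with decomposition group $\Delta$. If $\mathfrak p$ is one of them, write $\bar{\mathfrak p}$ for the other. Both are totally ramified in $N^{\rm cyc}$, and $\mu_5\not\subset N^{\rm cyc}_{\mathfrak p}$.

*The primes above $199$.* This prime is inert in $k$, and $76^2\equiv5\pmod{199}$. So $N$ has four primes $\lambda\mid199$, each with residue field $\mathbb F_\lambda=\mathbb F_{199^2}$, and $\Delta$ permutes them simply transitively. At the two with $\sqrt5\equiv76$, the element $\beta'^2\equiv-1/3$ is a square in $\mathbb F_{199}$, so $\beta\notin\mathbb F_{199}$. At the other two, $\beta\in\mathbb F_{199}$. The element $\tau$ exchanges the two pairs.

**Lemma 4.1.** *The class number of $N$ is prime to $5$. For each $\mathfrak p\mid5$, the localization map*
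$$\mathcal O_N[1/\bar{\mathfrak p}]^\times/5\longrightarrow\mathcal O_{\mathfrak p}^\times/5\ \oplus\ \bigoplus_{\lambda\mid199}\mathbb F_\lambda^\times/5\tag{4}$$
*is bijective.*

*Proof.* **The class number.** The extension $N/\mathbb Q(\sqrt5)$ is biquadratic. It therefore suffices to treat its intermediate fields $\mathbb Q(\sqrt5,\sqrt{19})$ and $\mathbb Q(\beta)\cong\mathbb Q(\beta')$. The first is biquadratic over $\mathbb Q$, and its quadratic subfields have class numbers $1,1,2$.

The discriminant of $\mathbb Q(\beta)$ divides that of $\mathbb Z[\phi,\beta]$, which is $7600$. So the Minkowski bound is less than $9$. The primes above $3$, $5$ and $7$ have norm at least $9$. The primes above $2$ are principal, because $2$ is inert in $\mathbb Q(\sqrt5)$ and $(\phi^2+\beta)(\phi^2-\beta)=2/\phi$. Hence $\mathbb Q(\beta)$ has class number $1$.

Both sides of (4) have dimension $8$, so it remains to prove surjectivity. By symmetry we may assume $\mathfrak p\nmid\pi$. The map is $\Delta$-equivariant, and each of the two summands on the right is a regular representation of $\Delta$.

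**Computation at $199$.** Every element of $\mathbb F_{199}$ is a fifth power. An element $x\in\mathbb F_{199^2}^\times$ is a fifth power exactly when $(x^{198})^8$ is a fifth root of unity. The fifth roots of unity have traces $2$, $61$ and $137$. The trace of $(x^{198})^8$ is $a_3$, where
$$a_0=\mathrm{Tr}(x)^2/\mathrm{Nm}(x)-2,\qquad a_{i+1}=a_i^2-2.$$
At a prime with $\sqrt5\equiv76$ we find the following values modulo $199$.

| $x$ | $\mathrm{Tr}$ | $\mathrm{Nm}$ | $a_0,a_1,a_2,a_3$ | fifth power? |
|---|---|---|---|---|
| $\pi\varepsilon^{-2}\equiv-7+39\sqrt{19}$ | $-14$ | $5$ | $77,156,56,149$ | no |
| $\varepsilon'$ | $78$ | $1$ | $112,5,23,129$ | no |
| $2+\beta$ | $4$ | $61$ | $194,23,129,122$ | no |
| $\eta$ | $20$ | $1$ | $0,197,2,2$ | yes |

At the other two primes, $2+\beta$ and $\eta$ lie in $\mathbb F_{199}$. We draw two conclusions.

First, $\phi$, $\eta$ and $\tau\eta$ map to zero in the second summand of (4).

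Second, the images of $\varepsilon'$, $2+\beta$ and $2+\beta'$ span the three nontrivial eigenspaces of that summand. Indeed, $\varepsilon'$ spans the nontrivial eigenspace on which $z=1$. The other two images lie in the plane where $z=-1$, and they have disjoint nonempty supports.

**Computation at $\mathfrak p$.** The logarithm identifies $\mathcal O_{\mathfrak p}^\times/5$ with $\mathfrak p/\mathfrak p^3$. The basis $5,\ \sqrt5,\ 5b,\ \sqrt5\,b$ consists of eigenvectors for the four characters of $\Delta$. We have
$$\log\phi=\tfrac12\log\frac{1+\sqrt5}{1-\sqrt5}\equiv\sqrt5\pmod{\mathfrak p^3}.$$
Next, $\eta+\eta^{-1}=3\sqrt5-9\equiv1\pmod{\mathfrak p}$, so $\eta^3\equiv-1\pmod{\mathfrak p}$. Therefore
$$-6\log\eta\equiv\eta^3-\eta^{-3}=2(\sqrt5-2)(125-54\sqrt5)\beta\pmod{\mathfrak p^3}.$$
Choose the sign of $b$ so that $\beta\equiv b\pmod{\mathfrak p}$. Then $\beta\equiv b(1+2\sqrt5)\pmod{\mathfrak p^2}$, and
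$$3\log\eta\equiv(2\sqrt5-5)\beta\equiv2\cdot\sqrt5\,b+3\cdot5b\pmod{\mathfrak p^3}.$$
Both coefficients are nonzero modulo $5$. So $\phi$, $\eta$ and $\tau\eta$ span the three nontrivial eigenspaces of the first summand. Together with the computation at $199$, this shows that (4) is onto on each nontrivial eigenspace.

**The trivial eigenspace.** In the completion $\mathbb Q_5$ of $k$ below $\mathfrak p$ we have $\sqrt{19}\equiv12$, $\pi\equiv8$ and $\varepsilon\equiv2^{-1}$ modulo $25$. Thus $\varepsilon$ is not a fifth power at $\mathfrak p$. The element $\pi\varepsilon^{-2}\equiv2^5$ is a fifth power at $\mathfrak p$, but by the table it is not one at $199$. These two elements span the trivial eigenspace. ∎

### 4.2. The curve

The curve displayed in Theorem A has $c_4=2^4\cdot7\cdot19\cdot61\cdot439$ and discriminant $-2^6\,3^5\,19^3\,199^5$. Hence
$$j(E)=-\frac{(4\cdot7\cdot61\cdot439)^3}{3^5\,199^5}.$$
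It has $4$ points over $\mathbb F_5$, so it is ordinary at $5$. It has no complex multiplication, because $j(E)\notin\mathbb Z$. From now on we use only the $j$-invariant and the good ordinary reduction at $5$, so the argument covers the twists.

We recall Klein's model of the modular curve of level $5$ (see [RS]). The fine moduli curve over $\mathbb Q$ of elliptic curves $A$ with a symplectic isomorphism $A[5]\cong\mathbb Z/5\oplus\mu_5$ is an open subset of the $u$-line, with
$$j=-\frac{(u^{20}-228u^{15}+494u^{10}+228u^5+1)^3}{u^5(u^{10}+11u^5-1)^5}.$$
Substituting $s=u^{-1}-1-u$ and $t=s+5/s$ gives
$$j=\frac{(t+5)^3(t^2-5)^3(t^2+5t+10)^3}{(t^2+5t+5)^5}.$$
At $t=-22/3$ this equals $j(E)$. We may take $s=(-11+2\sqrt{19})/3$. The quadratic equation for $u$ then has discriminant
$$\tfrac{16}9(11-2\sqrt{19})=\tfrac{16}9(2+\sqrt{19})^2/\pi.$$
So $\mathbb Q(u)=\mathbb Q(\beta+\beta')$, a quartic field whose only quadratic subfield is $k$. Put
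$$L=\mathbb Q(u,\mu_5)=N(\mu_5).$$
This is a Galois extension of $\mathbb Q$ of degree $16$, with two primes above $5$.

Let $A/\mathbb Q(u)$ be the curve given by the point $u$. Write $A[5]=W_1\oplus W_2$ with $W_1=\mathbb Z/5$ and $W_2=\mu_5$. We identify $A$ with $E$ over $\overline{\mathbb Q}$, and we use a basis of the Tate module lifting this decomposition. Put $L_\infty=L(A[5^\infty])$.

**Lemma 4.2.**

(a) *$A/L$ has good ordinary reduction above $5$ and has real quadratic type. Its bad primes are those above $3$ and $199$, and the reduction there is multiplicative.*

(b) *Each inertia group of $L_\infty/L$ above $199$ contains a matrix $1+5\nu$ with all four entries of $\nu$ nonzero modulo $5$.*

(c) *We have $-1\in G$, the fixed field of $-1$ is $L_\infty$, and $\mathrm{Gal}(L_\infty/L)=1+5M_2(\mathbb Z_5)$. As modules over this group, $X^-\cong X(A/L_\infty)$.*

*Proof.* By the moduli interpretation, an element of $G_{\mathbb Q}$ fixes $L$ exactly when it acts on $E[5]$ as $\pm1$. So the image of $G_{\mathbb Q}$ in $\mathrm{GL}_2(\mathbb F_5)$ is a nonabelian $2$-group.

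Its projective image contains the diagonal torus $C\cong\mathbb Z/4$, which is the image of $G_{\mathbb Q(u)}$. The Sylow $2$-subgroups of $\mathrm{PGL}_2(\mathbb F_5)$ are dihedral of order $8$, so the projective image is the normalizer of $C$. Thus $G_{\mathbb Q}$ permutes $W_1$ and $W_2$ transitively. The stabilizer of $W_1$ contains $G_{\mathbb Q(u)}$, so it is $G_k$.

(a) An inertia group above $5$ contains an element acting as $2$ on $W_v$ and trivially on $E[5]/W_v$. Its projective image generates $C$, so $W_v\in\{W_1,W_2\}$. Since $W_{\sigma v}=\sigma W_v$, the two lines correspond to the two primes of $k$ above $5$.

Over $L$, the curve $A$ is the twist of $E$ by the character through which $G_L$ acts on $E[5]$. This character is unramified above $5$, because $E[5]/W_v$ is. So $A/L$ has good ordinary reduction there. Away from $5$ it is semistable, since $A[5]\subset A(L)$. Its bad primes can therefore be read from $j$.

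(b) The prime $199$ is unramified in $L$, and $\mathrm{ord}_{199}\,j=-5$. By Tate uniformization, inertia contains an element $1+5\nu$ with $\nu$ nilpotent and nonzero modulo $5$. The kernel of $\nu$ modulo $5$ is the line coming from the roots of unity on the Tate curve.

This line is stable under the decomposition group in $G_{\mathbb Q}$. That group exchanges $W_1$ and $W_2$, since $199$ is inert in $k$. So the kernel is neither coordinate axis, and all entries of $\nu$ are nonzero modulo $5$.

(c) Let $\mathfrak g\subset M_2(\mathbb F_5)$ be the image of $G\cap(1+5M_2(\mathbb Z_5))$ under $1+5Y\mapsto Y$. It contains $\nu$ and is stable under $C$, so it contains $\mathfrak{sl}_2$. The trace is nonzero on $\mathfrak g$, because $\mu_{25}\not\subset\mathbb Q(E[5])$. Hence $\mathfrak g=M_2(\mathbb F_5)$, and the Frattini argument gives $G\supset1+5M_2(\mathbb Z_5)$.

The commutator of an antidiagonal matrix with $\mathrm{diag}(1,-1)$ is $-1$, so $-1\in G$. Therefore
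$$\mathrm{Gal}(F_\infty/L)=\{\pm1\}\times(1+5M_2(\mathbb Z_5)),$$
and $A$ is the twist of $E$ by the first projection. The remaining claims follow. ∎

### 4.3. The first-order obstruction

Let $S$ be the set of places above $3$, $5$, $199$ and $\infty$. Let $\chi$ be the quadratic character of $L/N$, so that $\mu_5\cong\mathbb F_5(\chi)$ over $N$. The $G_S(N)$-modules
$$M=(A/W_2)[5],\qquad M'=(A/W_1)[5]\otimes\chi$$
both fit into exact sequences
$$0\to\mathbb F_5\to B\to\mu_5\to0.$$
Over $L$ each has the form $M_\xi$, where $\xi(1+5Y)$ is one of the two off-diagonal entries of $Y$. By Lemma 4.2(b), both are ramified at every prime above $199$.

**Lemma 4.3.** *Let $B$ be $M$ or $M'$. Let $\mathfrak p,\mathfrak q$ be primes of $N$ above $5$, possibly equal. Let $Q$ be a $G_{N_{\mathfrak q}}$-quotient of $B$ into which the submodule $\mathbb F_5$ injects. Then the kernel of*
$$H^1(G_S(N^{\rm cyc}),B)\to H^1(N^{\rm cyc}_{\mathfrak p},\mu_5)\oplus H^1(N^{\rm cyc}_{\mathfrak q},Q)$$
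*is finite.*

*Proof.* The classes in the kernel that are unramified outside $5$ form a subgroup $Z$ of finite index. It is a discrete module over the pro-$5$ group $\Gamma=\mathrm{Gal}(N^{\rm cyc}/N)$. So it suffices to show that $Z^\Gamma=0$.

Since $\Gamma$ has cohomological dimension one, an element of $Z^\Gamma$ is the restriction of a class $x\in H^1(G_S(N),B)$. This class is unramified outside $5$. Let $\bar x\in N^\times/5$ be its image in $H^1(N,\mu_5)$.

The class $\bar x$ is trivial at $\mathfrak p$, because restriction to $N^{\rm cyc}_{\mathfrak p}$ is injective on $H^1(N_{\mathfrak p},\mu_5)$. At $\lambda\mid199$, the unramified class $x$ is represented by a cocycle with values in the inertia invariants of $B$. Since $B$ is ramified at $\lambda$, these invariants are $\mathbb F_5$. So $\bar x$ is trivial at $\lambda$ too.

The class number is prime to $5$, so $\bar x\in\mathcal O_N[1/\bar{\mathfrak p}]^\times/5$. The injectivity of (4) now shows that $\bar x$ is trivial.

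Hence $x$ comes from a character $y:G_S(N)\to\mathbb F_5$. The module $Q/\mathbb F_5$ is $0$ or $\mu_5$, so it has no invariants over $N^{\rm cyc}_{\mathfrak q}$. It follows that $y$ vanishes over $N^{\rm cyc}_{\mathfrak q}$. After subtracting a character of $\Gamma$, we may assume that $y$ is trivial at $\mathfrak q$.

Since $3$ splits in $k$, the residue fields of $N$ above $3$ have $3$ or $9$ elements. So $y$ is unramified above $3$. By reciprocity, the character that $y$ induces on
$$\mathcal O_{\bar{\mathfrak q}}^\times/5\oplus\bigoplus_{\lambda\mid199}\mathbb F_\lambda^\times/5$$
kills the image of $\mathcal O_N[1/\mathfrak q]^\times$. The surjectivity of (4) shows that $y$ is unramified everywhere. Thus $y=0$. ∎

*Proof of Theorem A.* We first show that $r(L_\infty/L)=0$ for the curve $A$. The group $\mathrm{Gal}(L_\infty/L_n)$ is the product of the scalars $1+5^{n+1}\mathbb Z_5$ and the first congruence subgroup of $\mathrm{SL}_2(\mathbb Z_5)$, so it is uniform. We apply Proposition 2.3 over $L_n$, with $M_\xi=M$.

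Write $R_{\mathfrak p}(K,B)$ for the group of classes in $H^1(G_S(K),B)$ that vanish above $\mathfrak p$. By Lemma 4.2(a), the map $R(L_n,M_\xi)\to R(L_n,\mathbb F_5)$ is the direct sum, over the two primes $\mathfrak p\mid5$ of $N$, of the maps
$$R_{\mathfrak p}(L_n,M)\to R_{\mathfrak p}(L_n,\mu_5).$$
Decompose the image of this map under $\mathrm{Gal}(L_n/N_n)$.

- The invariant part is a quotient of $R_{\mathfrak p}(N_n,M)$.
- The $\chi$-part lies in $R_{\mathfrak p}(N_n,\mathbb F_5)$. This group injects into $R_{\mathfrak p}(N_n,M)$, because $\mu_5\not\subset N_n$.

Restriction from $R_{\mathfrak p}(N_n,M)$ to $R_{\mathfrak p}(N^{\rm cyc},M)$ has kernel of dimension at most one. The target is finite by Lemma 4.3, applied with $\mathfrak q=\mathfrak p$ and $Q=M$.

So $r(L_\infty/L_n)$ is bounded independently of $n$. By (3) it equals $5^n\,r(L_\infty/L)$. Hence $r(L_\infty/L)=0$.

By Proposition 2.2(b), $X(A/L_\infty)$ is torsion and $\mathcal X[5]=0$. Above $3$ and $199$, the field $L_\infty$ contains the unramified $\mathbb Z_5$-extension and is infinitely ramified. The absolute Galois groups of its localizations there have order prime to $5$. The local terms in (2) therefore vanish. So $X(A/L_\infty)$ embeds in $\mathcal X$ and has no $5$-torsion.

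Finally, $X(A/L_\infty)$ is not small, by Lemma 3.1 and Proposition 2.2(a). These three properties are unchanged on passing between a group and an open subgroup. By Lemma 4.2(c), they hold for $X^-$. ∎

**Proposition 4.4.** *$X(A/L^{\rm cyc})$ is a torsion Iwasawa module with positive $\mu$-invariant.*

*Proof.* Consider the curve $A/W_2$, whose $5$-torsion is $M$. At the prime $\mathfrak p$ where $W_v=W_1$, the kernel of reduction in $M$ is the submodule $\mathbb F_5$. At the other prime $\mathfrak q$, it is a complement to $\mathbb F_5$.

Lemma 4.3 therefore shows that the $\mathrm{Gal}(L/N)$-invariant part of the residual Selmer group of $A/W_2$ over $L^{\rm cyc}$ is finite. The residual Selmer group differs from the $5$-torsion of the Selmer group by finite groups, namely local $H^0$ terms modulo $5$ and local terms at the bad primes. So the invariant part of $X((A/W_2)/L^{\rm cyc})$ is finitely generated over $\mathbb Z_5$.

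Using $M'$, the same holds for the $\chi$-part of $X((A/W_1)/L^{\rm cyc})$. Ranks are invariant under isogeny, so $X(A/L^{\rm cyc})$ is torsion. Its $\mu$-invariant is positive by Lemma 3.1. ∎

## 5. Proof of Theorem B

Let $E/F$ be balanced, with $W=E[p]\subset E(F)$. Then $\mu_p\subset F$ and the lines $W_v$ are not all equal. Let $g$ be the number of primes of $F^{\rm cyc}$ above $p$. The idea of cutting down a Selmer group by auxiliary ramified primes is familiar from work of Mazur and Rubin [MR].

**Lemma 5.1.** *Let $K=F_n$. There is an $m\in K^\times$ with*
$$r\big(K(\mu_{p^\infty},m^{1/p^\infty})/K\big)\le2g+3.$$
*It can be chosen so that its $\mathrm{Gal}(K/F)$-conjugates are linearly independent in $(F^{\rm cyc})^\times/p$.*

*Proof.* For a finite prime $v$, the Hilbert symbol $(\ ,\ )_v$, written additively, makes $V_v=K_v^\times/p$ a symplectic space.

**Step 1: a Lagrangian at $p$.** For $v\mid p$, write $V_v$ as an orthogonal sum of $\frac12[K_v:\mathbb Q_p]+1$ hyperbolic planes. Set one plane aside for each $v$, and label the others by the line $W_v$.

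Since $E$ is balanced, no label occurs on more than half of the labelled planes. They can therefore be matched in pairs with distinct labels, with at most one left over. For each pair, take the graph of an isomorphism between the two planes that negates the form. In each of the at most $g+1$ unmatched planes, take a line. The sum of these subspaces is a Lagrangian $P_p\subset\bigoplus_{v\mid p}V_v$.

Distinct lines of $W$ meet in zero, so the graphs contribute nothing to the following intersection:
$$\dim\Big((W\otimes P_p)\cap\bigoplus_{v\mid p}W_v\otimes V_v\Big)\le g+1.\tag{5}$$

**Step 2: the choice of $m$.** Let $\Sigma$ be a finite set of finite primes that contains those above $p$ and generates the class group of $K$. Let $V=\bigoplus_{v\in\Sigma}V_v$, with its form $\langle\ ,\ \rangle$.

The group $P_0=\mathcal O_{K,\Sigma}^\times/p$ is a Lagrangian subspace of $V$. Indeed, it injects by class field theory, it is isotropic by reciprocity, and it has half the dimension of $V$ by the unit theorem.

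Let $P\subset V$ be the sum of $P_p$ and the lines spanned by uniformizers at the primes of $\Sigma$ not above $p$. This is also Lagrangian. Let $u_1,\dots,u_s$ be a basis of a complement of $P\cap P_0$ in $P$.

We use the following consequence of Chebotarev's theorem for ray class fields. Given $a_v\in K_v^\times$ at finitely many primes $v$, there are infinitely many degree one primes $q$ for which some element of $K^\times$ lies in each $a_v(\mathcal O_v^\times)^p$, has valuation $1$ at $q$, and is a unit elsewhere.

Choose such pairs $(q_i,\pi_i)$ successively for $i=1,\dots,s$. We require that $\pi_i$ map to $u_i$ in $V$, and that it be the $p$-th power of a unit at each $q_j$ with $j<i$. Since $\langle u_i,u_j\rangle=0$, reciprocity shows that $\pi_j$ is then also a $p$-th power at $q_i$.

Lastly choose $(q_0,\pi_0)$ so that $\pi_0$ is the $p$-th power of a unit at $q_1,\dots,q_s$, and so that
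$$m=\pi_0\pi_1\cdots\pi_s$$
is a unit at every prime of $\Sigma$. Take $q_0$ unramified over $\mathbb Q$, with a residue characteristic not used before. The valuations at the conjugates of $q_0$ then give the asserted independence.

**Step 3: the bound.** Let $S$ consist of $q_0,\dots,q_s$ and the places above $p\infty$. Let $\xi$ be the Kummer character of $m$. The subgroup
$$\tilde P=(P\cap P_0)\oplus\langle\pi_1,\dots,\pi_s\rangle\subset K^\times/p$$
maps isomorphically onto $P$. Let $\tilde P_p\subset\tilde P$ be the preimage of $P_p$.

Suppose $x\in H^1(G_S(K),\mu_p)$ satisfies $x\cup\xi=0$. We claim that $x\in\tilde P_p+\langle m\rangle$. After multiplying $x$ by a power of $m$, we can write $x=x_0\prod_{i\ge1}\pi_i^{a_i}$ with $x_0\in P_0$. For $i\ge1$,
$$0=(x,m)_{q_i}=(x_0,\pi_i)_{q_i}=-\langle x_0,u_i\rangle.$$
Also $x_0$ is orthogonal to $P\cap P_0$. So $x_0\in P^\perp=P$, and $x\in\tilde P$. The valuations of $x$ at the primes of $\Sigma$ not above $p$ vanish modulo $p$, so $x\in\tilde P_p$. This proves the claim.

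The connecting map for $M_\xi$ is cup product with $\xi$, up to sign. So the image of $R(K,M_\xi)\to R(K,\mathbb F_p)$ lies in $W\otimes(\tilde P_p+\langle m\rangle)$. By (5), it has dimension at most $g+3$. The Galois group of the false Tate curve extension is uniform, since $\mu_p\subset K$. Proposition 2.3 gives the bound. ∎

*Proof of Theorem B.* Choose $n$ with $d=p^n>2g+3$, and take $K$ and $m$ from Lemma 5.1. Let $m_1=m,\dots,m_d$ be the conjugates of $m$ over $F$, and put
$$F_\infty=F^{\rm cyc}(m_1^{1/p^\infty},\dots,m_d^{1/p^\infty}).$$
This is an admissible extension of $F$, with $H\cong\mathbb Z_p^d$. The group $U=\mathrm{Gal}(F_\infty/K)$ acts on $H$ by scalars.

We claim that
$$r(F_\infty/K)\le r\big(F^{\rm cyc}(m^{1/p^\infty})/K\big).$$
Remove the $m_i$ with $i>1$ one at a time. By Lemma 2.1(a), each step reduces a presentation matrix of $\mathcal Y_S$ modulo an element $y=\sigma-1$, where $\sigma$ generates a normal subgroup isomorphic to $\mathbb Z_p$. Columns that are independent modulo $y$ are independent, because a relation between them can be divided by the highest power of $y$ dividing all its coefficients. This proves the claim.

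By (3), $p^n\,r(F_\infty/F)\le2g+3<p^n$. Since $r(F_\infty/F)$ is an integer, it is zero.

We now pass to a false Tate curve extension. Over $K$, the module $\mathcal Y_S$ is $\Omega(U)$-torsion. Choose a nonzero annihilator of each of finitely many generators, and let $f\ne0$ be their product. Write
$$f=\sum_jc_j(\gamma-1)^j,\qquad c_j\in\Omega(H)=\mathbb F_p[[Y_1,\dots,Y_d]],$$
where $\gamma$ lifts a generator of $U/H$ and the $Y_i$ correspond to the basis of $H$ dual to the $m_i$.

Fix $j$ with $c_j\ne0$. Only finitely many monomials of $c_j$ are minimal under divisibility. Let $p^a$ exceed all their exponents. The substitution $Y_i\mapsto Y^{p^{a(i-1)}}$ sends these monomials to distinct powers of $Y$, and the lowest of these powers cannot cancel. So $c_j$ has nonzero image.

This substitution corresponds to the subextension $F^{\rm cyc}(m'^{1/p^\infty})$ with $m'=\prod m_i^{p^{a(i-1)}}$. Each chosen annihilator remains nonzero in the corresponding quotient ring. Hence $r=0$ for this extension of $K$.

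Both parts of the theorem now follow from Proposition 2.2(b). ∎

**Lemma 5.2.** *Let $E/F$ have good ordinary reduction above $p$. A curve of minimal stable Faltings height in its finite $F$-isogeny class is balanced.*

*Proof.* Let $E$ be such a curve and put $K=F(E[p])$. For a line $W'\subset E[p]$, let
$$\delta(W')=\frac1{[K:\mathbb Q]}\sum_{v\,:\,W_v=W'}[K_v:\mathbb Q_p].$$
A line with $\delta(W')>\frac12$ is unique, so it is defined over $F$. Its closure over $\mathcal O_v$ is of multiplicative type if $W'=W_v$, and étale otherwise. Faltings' isogeny formula [Fa, Lemma 5] gives
$$h(E/W')-h(E)=\big(\tfrac12-\delta(W')\big)\log p<0.$$
This contradicts minimality. ∎

*Proof of the Corollary.* Membership of the dual Selmer group in $\mathfrak M_H(G)$ is invariant under isogeny.

Assume the first condition, and take $E'$ as in Lemma 5.2. For finite $K/F$, Theorem B shows that $X(E'/K(E'[p])^{\rm cyc})$ is finitely generated over $\mathbb Z_p$. The restriction map on Selmer groups has finite kernel, so the same holds over $K^{\rm cyc}$.

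Conversely, given an admissible extension, pass to an open pro-$p$ subgroup of its Galois group and apply the known case [CS, Theorem 2.1] to $E'$. ∎

## 6. Proof of Theorem C

**Part 1.** Choose a real quadratic field $k$ in which $p=v_1v_2$ splits, and a curve $E_0/\mathbb Q$ with good ordinary reduction at $p$. Put $F'=k(E_0[p])$. Let $Y/F'$ be a geometrically connected component of the fine moduli curve with full level $p$ structure.

For a prime $v$ of $F'$ above $v_i$, let $\mathcal U_v\subset Y(F'_v)$ be the open set where the curve has good ordinary reduction and the $i$-th basis vector spans $W_v$. It is nonempty, as one sees by choosing a suitable level structure on $E_0$.

Moret-Bailly's theorem [MB, Théorème 1.3] gives a finite extension $F/F'$ in which these primes split completely, and a point of $Y(F)$ lying in $\mathcal U_v$ at every place above each $v$. The corresponding curve $E/F$ has real quadratic type. Apply Lemma 3.1 and Theorem B.

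**Part 2.** Put
$$k=\mathbb Q(\sqrt{22}),\qquad F'=\mathbb Q(\sqrt{-2},\sqrt{-11}),\qquad F=F'(\mu_3).$$
The prime $3$ splits completely in $F'$; write $3=v_1v_2$ in $k$.

The curve $x^3+y^3+z^3=xyz$ has good ordinary reduction at $3$ and has all its $3$-torsion rational over $F$. So the sets $\mathcal U_v$, defined as above but over $F$, are nonempty. The modular curve of level $3$ is rational. Weak approximation therefore gives curves $E/F$ of real quadratic type, with infinitely many $j$-invariants.

Let $F_\infty$ be the compositum of $F$ with the $\mathbb Z_3^2$-extension of $\mathbb Q(\sqrt{-2})$. By Lemma 3.1 and Proposition 2.2, it suffices to prove that $r(F_\infty/F)=0$. Let $S$ be the set of places above $3\infty$.

*Units.* The three quadratic subfields of $F'$ have class number $1$, so the class number of $F'$ is prime to $3$. We claim that for $j=1,2$ the map
$$\mathcal O_{F'}[1/3]^\times/3\to\bigoplus_{w\mid v_j}(F'_w)^\times/3\tag{6}$$
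is onto. Each eigenspace of complex conjugation on the target is $\mathbb Q_3^\times/3$.

The plus part is spanned by $3$ and the unit $\varepsilon=197+42\sqrt{22}$, since $\varepsilon\not\equiv\pm1\pmod9$. For the minus part, use $\alpha/\bar\alpha$ with $\alpha=1+\sqrt{-2}$ and $\alpha=(1+\sqrt{-11})/2$. Both values of $\alpha$ have norm $3$. The unit roots of their minimal polynomials in $\mathbb Z_3$ are $5$ and $7$ modulo $9$. Since $5/7\not\equiv\pm1\pmod9$, the two images are independent. This proves the claim.

The source of (6) has dimension $5$, so the kernel is a line. It is spanned by an element $x_j=(5\pm\sqrt{22})\varepsilon^a$, chosen to be a cube at $v_j$. This element has norm $3$, so at the other prime of $k$ above $3$ it equals $3$ times a cube.

*The character.* Let $\xi$ be the cubic character of $\mathbb Q(\sqrt{-2})$ of conductor $(1+\sqrt{-2})^2$. It factors through the $\mathbb Z_3^2$-extension. It is nonzero on the prime $(1-\sqrt{-2})$, since $5\not\equiv\pm1\pmod9$. By reciprocity, at the two primes $w,w'$ of $F$ above either $v_j$, its local components satisfy
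$$\xi_w(3)=-\xi_{w'}(3)\ne0.\tag{7}$$

*The vanishing.* We show that $\mathcal H^1(M_\xi)\to\mathcal H^1(\mathbb F_3)$ is zero. The complex splits according to $W=W_1\oplus W_2$. By symmetry it suffices to treat the summand for $W_1$.

A class in this summand is given by a cocycle $y:G_S(F)\to M_\xi$ and elements $m_w\in M_\xi$ for $w\mid v_2$, with $y=\partial m_w$ on $G_{F_w}$. Denote images in the quotient $\mathbb F_3$ by bars. Then $\bar y$ is a character that is trivial above $v_2$, and $\bar y\cup\xi=0$.

The $\mathrm{Gal}(F/F')$-invariant part of $\bar y$ descends to $F'$. By reciprocity and the surjectivity of (6) for $j=1$, it is also trivial above $v_1$. It is then unramified everywhere, hence zero.

The anti-invariant part is the Kummer character of an element in the kernel of (6) for $j=2$, that is, of a power $x_2^e$. At a prime $w\mid v_1$, the equation $\bar y\cup\xi=0$ gives $e\,\xi_w(3)=0$. By (7), $\bar y=0$.

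So $y$ is a character, and it equals $\bar m_w\xi$ at each $w\mid v_2$. Reciprocity for $y$, applied to $x_1$, gives
$$\bar m_w\xi_w(3)+\bar m_{w'}\xi_{w'}(3)=0.$$
By (7), $\bar m_w=\bar m_{w'}$. The image $(0,(\bar m_w,\bar m_{w'}))$ of our class is therefore a coboundary. Proposition 2.3 gives $r(F_\infty/F)=0$. ∎
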